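\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\fB}{\mathfrak B}\newcommand{\fF}{\mathfrak F}\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}\newcommand{\fS}{\mathfrak S}\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}\newcommand{\eps}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\tw}{\mathrm{tw}}\newcommand{\gl}{\mathrm{gl}}
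\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\covol}{covol}\DeclareMathOperator{\Div}{div}

\begin{document}
\title[A degeneration formula with normal crossings]{A degeneration formula\\ for orbifolds with normal crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a degeneration formula for the Gromov--Witten invariants of Deligne--Mumford stacks along an arbitrary simple normal crossings degeneration, in all genera. It is a finite sum over graphs with explicit determinants as coefficients. Each vertex contributes a relative invariant of a stratum, and each edge contributes the ordinary Chen--Ruan pairing of a stratum. No blow-up of the target or of an evaluation space enters the formula.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Degenerations with two components}
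When a smooth projective variety degenerates to a transversal union $X_1\sqcup_DX_2$, its Gromov--Witten invariants are expressed through the relative invariants of the pairs $(X_i,D)$. This is the formula of Li--Ruan, Ionel--Parker and Jun Li \cite{LR,IP,Li}. Abramovich and Fantechi proved it for Deligne--Mumford stacks \cite[Theorem 0.4.1]{AF}, and Chen, Li, Sun and Zhao for symplectic orbifolds \cite{CLSZ}.

The formula is a sum over bipartite graphs. A vertex contributes a relative invariant. An edge contributes an intersection multiplicity and the K\"unneth decomposition of the diagonal in the orbifold cohomology of $D$.

\subsection{Degenerations with normal crossings}
A general family can only be brought to a form in which the special fiber has simple normal crossings. For varieties, logarithmic Gromov--Witten theory \cite{GS,Ch,AC} attaches invariants to such a fiber, and \cite{ACGS1} writes them as a sum over rigid tropical curves. The difficulty is to split the terms of that sum.

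The gluing theorem of \cite{ACGS2} does this on the level of moduli stacks, and Parker's formula \cite{Pa} does it in the refined cohomology of exploded manifolds. Ranganathan \cite{Ra} and Maulik--Ranganathan \cite{MR1} obtain a numerical formula whose insertions live on blow-ups of products of strata; these blow-ups depend on the discrete data. In \cite{MR2} such insertions are removed inductively, as part of a reconstruction theorem. Wu \cite{Wu} gives an explicit splitting rule when the gluing strata are toric. Related results on logarithmic modifications and on splitting the source curve are in \cite{Jo,HHS}. Twisted logarithmic maps to stacks were constructed in \cite{CJR}, but we know of no orbifold degeneration formula that allows triple points.

We extend the formula of \cite{AF} to any number of components, with no hypothesis on the strata, and keep its shape. The closed form obtained here appears to be new for varieties as well.

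\subsection{The displacement method}
A curve in the special fiber that is a limit of smooth curves satisfies more conditions than the matching of its branches at the nodes. Some of the extra conditions cut out a subtorus. We treat these by a generic displacement, an idea of Fulton and Sturmfels \cite{FS} which was applied to gluing in \cite{Wu}; see also \cite{VW}.

The other conditions come from the boundary of the stratum containing a node. Let $f,f'$ be the orders of vanishing of a boundary equation at the two branches. The logarithmic matching condition is the ordinary one minus the divisor $\min(f,f')$. We show that this divisor can also be displaced. It breaks into three signed rays and a quadrant in the $(f,f')$-plane, and the quadrant carries a Chern class (Lemma \ref{L:displace}).

After displacement, the curves at the vertices may have acquired new nodes, so the process must be repeated. If each edge is displaced by an amount proportional to its own length, the whole iteration is recorded by one linear system over $\RR[[\eps]]$.

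\subsection{The degeneration formula}

\begin{theorem}\label{T:main}
For every normal crossings orbifold $W_0$,
\begin{multline*}
\Big\langle\prod_{j=1}^n\psi_j^{k_j}\gamma_j\Big\rangle^{W_0}_{g,\beta}
=\sum_{G\in\Omega}\frac{\sgn(G)\,|\det\Phi_G|}{(|P|)_{2|E(G)|}}\\
\cdot\sum_{\sum\beta_v=\beta}\ \sum_{\substack{\delta_e\in F_e\\ e\in E(G)}}\pm
\prod_{v}\Big\langle\prod_{j\text{ at }v}\psi_j^{k_j}\gamma_j\ \Big|\ \prod_{h\text{ at }v}\delta_h\Big\rangle_{v,\beta_v}.
\end{multline*}
Only finitely many $G$ contribute.
\end{theorem}

We deduce this from an identity in the Chow group, Theorem \ref{T:cycle}.

\subsubsection{Guide to the left hand side}
\begin{enumerate}
\item Let $T\subset\Gm^m$ be the kernel of the product map, and put $\cA=[\bA^m/T]$. A morphism to $\cA$ consists of line bundles with sections $(L_i,s_i)_{i=1}^m$ and a trivialization of $\bigotimes L_i$. Define $\cA_0$ by $s_1\cdots s_m=0$, and $\cA_I$ by $s_i=0$ for $i\in I$.
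\item A \emph{normal crossings orbifold} is a proper Deligne--Mumford stack $W_0$ with projective coarse space, together with a smooth morphism $W_0\to\cA_0$. For $I\ne\emptyset$ the \emph{stratum} $X_I$ is the preimage of $\cA_I$. It is smooth, and may be empty or disconnected. For $m=2$ we get the first-order smoothable stacks of \cite{AF}.
\item $\beta$ is a curve class, the $k_j$ are nonnegative integers, and the $\gamma_j$ are homogeneous cohomology classes on the rigidified inertia stack of $W_0$.
\item The bracket is the integral against the virtual class of Definition \ref{D:vir}. If $W_0$ is the special fiber of a family, it computes invariants of the smooth fibers (Proposition \ref{P:definv}). Every one-parameter degeneration of projective orbifolds has a model of this kind (Proposition \ref{P:reduction}).
\end{enumerate}

\subsubsection{Guide to the right hand side}\label{S:guide}
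\begin{enumerate}
\item Put $N=\{x\in\ZZ^m:\sum x_i=0\}$ and $N_I=N\cap\ZZ^I$. A \emph{type} is a connected graph with the following data. A vertex $v$ has a genus $g_v$ and a nonempty set $I_v\subset\{1,\dots,m\}$. A half-edge $h$, at the vertex $v(h)$, has an index $r_h\ge1$ and a slope $u_h\in r_h^{-1}N$, with $u_{h,i}\ge0$ for $i\notin I_{v(h)}$. Legs are numbered and have slope $0$. On an edge $e=\{h,h'\}$ we require $r_h=r_{h'}=:r_e$ and $u_{h'}=-u_h$. We write $S_h$ or $S_e$ for the support of $u_h$.

\item Let $\nu$ bound the number of nodes of an $n$-pointed twisted stable map to $W_0$ of genus $g$ and class $\beta$. Fix any finite set $P\subset\RR_{>0}^m$ of at least $2\nu$ vectors whose coordinates are algebraically independent over $\QQ$. Put $(a)_k=a(a-1)\cdots(a-k+1)$.

\item A \emph{diagram} $G$ is a type whose edges have nonzero slopes, with two further decorations. The halves $h$ of the edges carry distinct \emph{labels} $p_h\in P$. On each edge $e=\{h,h'\}$, each $i\notin S_e$ is given one of five \emph{states}: free, matched, pinned at $h$, pinned at $h'$, or Chern.

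\item The sign $\sgn(G)$ is $-1$ to the number of pinned or Chern states. Let $J_e$ be the set of all $i$ that are not free on $e$, including those in $S_e$. Let $c_e=\prod c_1(L_i)$, the product being over the $i$ in the Chern state on $e$.

\item Take unknowns $\ell_e\in\RR[[\eps]]$ and $x_v\in\RR[[\eps]]^{I_v}\subset\RR[[\eps]]^m$, with $\sum_ix_{v,i}=1$ for each $v$. Put $y_h=x_{v(h)}-\eps\ell_ep_h$. On each edge impose
\begin{equation}\label{E:system}
\begin{aligned}
y_{h',i}-y_{h,i}&=\ell_eu_{h,i}&&\text{if $i\in S_e\smallsetminus\{\min S_e\}$ or $i$ is matched,}\\
y_{h,i}&=0&&\text{if $i$ is pinned at $h$.}
\end{aligned}
\end{equation}
The linear part of this system at $\eps=0$ is a map $\Phi_G$ from $\bigoplus_vN_{I_v,\RR}\oplus\RR^{E(G)}$ to $\RR^{\{\text{equations}\}}$. Its determinant is taken in bases of the evident lattices.

\item Order $\RR[[\eps]]$ so that $\eps$ is positive and infinitesimal. A solution of \eqref{E:system} is \emph{admissible} if
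\begin{enumerate}
\item $\ell_e>0$ for all $e$, and $x_{v,i}>0$ for all $i\in I_v$;
\item $y_{h,i},y_{h',i}\ge0$ whenever $i\notin S_e$ is not free;
\item $\eps\ell_e$ divides $x_{v(h),i}$ and $x_{v(h'),i}$ whenever $i\notin S_e$ is not matched.
\end{enumerate}
Then $\Omega$ is the set of isomorphism classes of diagrams of total genus $g$ with $n$ legs such that $\Phi_G$ is invertible and the unique solution of \eqref{E:system} is admissible.

\item The bracket $\langle\ |\ \rangle_{v,\beta_v}$ is the invariant of the stratum $X_{I_v}$ in genus $g_v$ and class $\beta_v$, with indices $r_h$ and contact data $u_h$ (Definition \ref{D:vertex}). It is a relative invariant of a component if $|I_v|=1$, and a rubber invariant otherwise.

\item $F_e$ is a homogeneous basis of the cohomology of the inertia stack $\cI(X_{J_e})$. Let $\tilde\delta^\vee$ be the Chen--Ruan dual of $\delta$, normalized so that $\sum\delta\times\tilde\delta^\vee$ is the class of the graph of the inversion $\iota$. Orient each edge as $(h,h')$, and put $\delta_h=c_e\delta_e$ and $\delta_{h'}=\tilde\delta_e^\vee$. The sign $\pm$ is the Koszul sign for reordering $\prod_j\gamma_j\prod_e\delta_h\delta_{h'}$ as in the formula.
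\end{enumerate}

\subsubsection{Two examples}
Let $m=2$. There are no states, and each edge gives one equation and one unknown. A vertex with $|I_v|=2$ would give an extra unknown, so none occurs. Thus $\Omega$ consists of all labelled bipartite graphs with slopes $(-d_e,d_e)$, $d_e>0$, at the vertices in $X_1$, and $|\det\Phi_G|=\prod d_e$. Averaging over the labels amounts to dividing by the number of automorphisms. Together with Proposition \ref{P:compare}, this recovers the formula of \cite{AF}.

Let $m=3$. Join a vertex with $I=\{1,2,3\}$ to three vertices with $I=\{1\},\{2\},\{3\}$, at which the slopes are $(-2,1,1)$, $(1,-2,1)$, $(1,1,-2)$. This gives six equations in five unknowns, so the diagram is not in $\Omega$. If the last vertex is given $I=\{1,3\}$ instead, then $|\det\Phi_G|=3$. This is the multiplicity found for the cubic surface in \cite{ACGS1}.

\subsection{Outline of the paper}
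Section \ref{S:inv} defines the invariants. Section \ref{S:models} constructs toroidal models for the cycles involved. Section \ref{S:split} proves the displacement lemma and splits a single type. Section \ref{S:formula} carries out the iteration. Appendix \ref{A:reduction} treats the reduction to normal crossings, and Appendix \ref{A:compare} the comparison with expansions.

\subsection{Conventions}
We work over $\mathbb C$. Cohomology and Chow groups \cite{Kr} have rational coefficients. A curve class is an algebraic equivalence class of one-cycles on the coarse space. Cotangent lines $\psi_j$ are those of the coarse curve. We write $T_I\subset T$ for the torus with cocharacter lattice $N_I$, and $\mathbf 1_I\in\RR^m$ for the indicator vector of $I$.

\section{Degenerate and relative invariants}\label{S:inv}

\subsection{Stacks of maps}\label{S:maps}
As in \cite{ACW,AW}, all our virtual classes are pulled back from the universal target. Let $\fM$ be the stack of twisted prestable curves with a morphism to $\cA$, not necessarily representable. The markings are of two kinds: a \emph{leg} is a gerbe $\Sigma_j$, and a \emph{root} is a gerbe $\Sigma_h$ with a section. The genus and the markings will be clear from the context. The stack $\fM$ is affine over the stack of $T$-torsors on twisted curves, so it is algebraic and locally of finite type. It carries the function $t=s_1\cdots s_m$, whose zero locus we call $\fM_0$.

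Let $K$ be the stack of twisted stable maps to $W_0$ with the same markings. For each curve class it is a proper Deligne--Mumford stack \cite{AV}, so in any argument we may restrict to open substacks of $\fM$ of finite type. Let $\Theta$ be the relative tangent bundle of $W_0\to\cA_0$, and let $\pi$ be the universal curve. The morphism $\rho:K\to\fM_0$ has a perfect obstruction theory dual to $R\pi_*\Theta$. For $\fS\to\fM_0$ of Deligne--Mumford type we obtain a virtual pullback
\[
\rho^!:A_*(\fS)\to A_*(K_\fS),\qquad K_\fS=K\times_{\fM_0}\fS .
\]
It commutes with Gysin maps, Chern classes and projective pushforward, and it is functorial for compatible obstruction theories \cite{Ma}.

We also use Costello's formula, in the form proved in \cite{HW}. Let $\fS'\to\fS$ be a morphism of Deligne--Mumford type between integral stacks, which is proper of degree $d$ over a dense open substack. If $K_{\fS'}\to K_\fS$ is proper, it carries $\rho^![\fS']$ to $d\,\rho^![\fS]$.

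\subsection{Invariants of the singular fiber}
Suppose there are no roots. The locus $t\ne0$ in $\fM$ is $\fM^\tw_{g,n}\times\Gm$. Let $Z$ be its closure, and let $Z_0\subset Z$ be the divisor $t=0$.

\begin{definition}\label{D:vir}
We put $[K]^\vir=\rho^![Z_0]$.
\end{definition}

\begin{proposition}\label{P:definv}
Let $W\to B$ be a flat proper morphism from a smooth Deligne--Mumford stack to a smooth connected curve, with coarse space $\underline W$ projective over $B$. Suppose that the only singular fiber is a reduced simple normal crossings divisor $W_0=X_1+\dots+X_m$. Take insertions from the rigidified inertia stack of $W$, and sum over the curve classes with a given image in $H_2(\underline W,\ZZ)$. Then the invariants of $W_0$ equal the orbifold Gromov--Witten invariants of any smooth fiber.
\end{proposition}
\begin{proof}
The smooth fibers all have the same invariants, so we may shrink $B$ and choose an \'etale coordinate $t$ vanishing only at the special point. The bundles $\cO(X_i)$ define a smooth morphism $W\to\cA\times_{\bA^1}B$. Take the virtual pullback of $[Z\times_{\bA^1}B]$ to the stack of twisted stable maps to the fibers, which is proper over $B$. Virtual pullback commutes with Gysin restriction to a point of $B$. At the special point the restriction is $\rho^![Z_0]$. At any other point it is the virtual pullback of $[\fM^\tw_{g,n}]$, which is the class of \cite{AGV}.
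\end{proof}

\subsection{The class of a type}
From now on a type may also have roots. A root has an index and a slope, again with $u_{h,i}\ge0$ for $i\notin I_{v(h)}$. Automorphisms fix legs and roots.

A \emph{realization} of a type $\tau$ consists of vectors $x_v\in\RR_{>0}^{I_v}$ and lengths $\ell_e>0$ with
\begin{equation}\label{E:tropical}
x_{v(h')}-x_{v(h)}=\ell_eu_h\qquad\text{for every edge }e=\{h,h'\}.
\end{equation}
Its \emph{height} is $\sum_ix_{v,i}$, which does not depend on $v$. Suppose $\tau$ is realizable. Then the set $I_e=I_{v(h)}\cup S_e$ is the same for both halves of $e$. Let $V_\tau\subset\bigoplus N_{I_v,\RR}\oplus\RR^{E(\tau)}$ be the space of solutions of \eqref{E:tropical}. We call $\tau$ \emph{rigid} if $V_\tau=0$. Consider the map of lattices
\begin{equation}\label{E:lattice}
\begin{aligned}
\partial_\tau:\bigoplus_vN_{I_v}\oplus\bigoplus_er_e\ZZ&\longrightarrow\bigoplus_eN_{I_e},\\
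(x,\ell)&\longmapsto(x_{v(h')}-x_{v(h)}-\ell_eu_h)_e.
\end{aligned}
\end{equation}
Its kernel $\Lambda_\tau$ is a lattice in $V_\tau$. Let $H_\tau$ be the kernel of the associated homomorphism of tori $\prod T_{I_v}\times\Gm^{E(\tau)}\to\prod T_{I_e}$. Its identity component is $T_\tau=\Lambda_\tau\otimes\Gm$, and the index $n_\tau=[H_\tau:T_\tau]$ is the order of the torsion subgroup of $\operatorname{coker}\partial_\tau$.

Let $\Theta_h$ denote the tangent line of a twisted curve at $h$. Let $U_\tau$ classify twisted curves whose dual graph is identified with that of $\tau$, together with a nonzero vector in $\Theta_h\otimes\Theta_{h'}$ for each edge. Such a curve has a canonical map to $\cA_0$. On the normalized component $C_v$ put
\begin{equation}\label{E:standard}
L_i=\cO\Big(\sum_{h\text{ at }v}r_hu_{h,i}\Sigma_h\Big),\qquad
s_i=\begin{cases}0&i\in I_v,\\ \text{the canonical section}&i\notin I_v.\end{cases}
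\end{equation}
At a node, glue $L_i$ by the $r_eu_{h,i}$-th power of the given vector. The sections agree there: both vanish if $i\in I_e$, and both equal $1$ otherwise.

Let $\Gm^{E(\tau)}$ scale the vectors and let $T_{I_v}$ scale the bundles on $C_v$. Given two points of $U_\tau$ over the same curve, the isomorphisms between their maps to $\cA_0$ are precisely the elements of $H_\tau$ carrying one point to the other. Hence there is a representable quasi-finite morphism
\[
\phi_\tau:[U_\tau/T_\tau]\to\fM_0 .
\]
Let $Z_\tau$ be the closure of its image. Let $K_\tau\subset K$ be the closed substack where each root $h$ maps to $X_{I_{v(h)}\cup S_h}$.

\begin{definition}\label{D:vertex}
For a translation invariant volume $\omega$ on $V_\tau$, put
\[
[\tau,\omega]=\Big(\prod_{\text{roots }h}r_h\Big)\covol_\omega(\Lambda_\tau)\,\deg(\phi_\tau)\;\rho^![Z_\tau]\ \in A_*(K_\tau).
\]
If $\tau=v$ has no edges, then $V_v=N_{I_v,\RR}$ has its lattice volume, and we get the class $[v]=(\prod r_h)\rho^![Z_v]$. The bracket $\langle\ |\ \rangle_{v,\beta_v}$ is the integral against the part of $[v]$ of class $\beta_v$. Roots are evaluated in inertia stacks, using their sections.
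\end{definition}

Thus $Z_v$ is simply the closure of the locus of smooth curves satisfying \eqref{E:standard}. The factor $r_h$ compensates for the choice of a section, which has degree $1/r_h$.

\subsection{Gluing}
Cut a type along its edges, so that their halves become roots. Choose nonempty sets $J_e\supset S_e$, and put
\[
\Delta=\prod_e(\mathrm{id},\iota):\prod_e\cI(X_{J_e})\to\prod_e\cI(X_{J_e})^2 .
\]
Let $\Delta_\cA$ be the product of the diagonals of the $\cA_{J_e}$. Pulling back by $\Delta_\cA$ means passing to the torsor of isomorphisms between the $T$-torsors at $h$ and $h'$, and then imposing $s_i(h)=s_i(h')$ for $i\notin J_e$.

For each vertex let $\fS_v$ be an integral stack, finite over the corresponding $\fM_0$. Assume that at each half $h$ of an edge $e$, the sections $s_i$ with $i\in J_e$ vanish, and $\mu_{r_e}$ acts on $L_i$ as it does on $\Theta_h^{r_eu_{h,i}}$. Put $\fS=\prod\fS_v$, and let $\fS'$ be its pullback by $\Delta_\cA$. Identifying the gerbes by their sections, with the band inverted, gives a gluing morphism $\gl:\fS'\to\fM_0$.

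\begin{lemma}\label{L:glue}
The stack $K_{\fS'}$ is the pullback of $\prod K_{\fS_v}$ by $\Delta$, and
\[
\rho^!\Delta_\cA^![\fS]=\Delta^!\prod_v\rho^![\fS_v].
\]
\end{lemma}
\begin{proof}
The glued curve is a pushout \cite[Appendix A]{AGV}, and a map from it is representable and stable exactly when its pieces are. This gives the first claim.

The evaluation at $h$ lands in the open and closed substack $\cI_e\subset\cI(X_{J_e})$ where the automorphism has order $r_e$ and acts on the $L_i$ as prescribed. For $i\notin J_e$ we have $u_{h,i}=0$, so these $s_i$ are invariant local coordinates. Hence $\cI_e\to\cA_{J_e}$ is smooth, and its relative tangent bundle is the invariant part $\Theta^{\mu_{r_e}}$. Identify the target of the evaluation at $h'$ with $\cI_e$ by $\iota$. Then $\Delta$ factors as
\[
\cI_e\to\cI_e\times_{\cA_{J_e}}\cI_e\to\cI_e\times\cI_e .
\]
The second arrow is a flat base change of $\Delta_\cA$, and its Gysin map commutes with $\rho^!$. The first arrow has normal bundle $\Theta^{\mu_{r_e}}$. The normalization sequence of the glued curve gives the triangle
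\[
R\pi_*\Theta\to\bigoplus_vR\pi_{v*}\Theta\to\bigoplus_e\Theta^{\mu_{r_e}}\xrightarrow{+1}.
\]
As in \cite[Section 5.3]{AGV}, this makes the two obstruction theories compatible over the first arrow. Functoriality of virtual pullback concludes the proof.
\end{proof}

\section{Toroidal models}\label{S:models}

\subsection{Construction and properness}
A \emph{toroidal stack} is a fine saturated logarithmically smooth algebraic stack. Its closed strata $V(\sigma)$ correspond to cones $\sigma$. A \emph{piecewise linear function} is a section $f$ of $\overline M^{\mathrm{gp}}$, or equivalently a Cartier divisor supported on the boundary. It has a line bundle $\cO(f)$, which has a canonical section when $f\ge0$.

Let $v$ be a type with one vertex, no edges and at least one root. A \emph{degeneration} of $v$ is a realizable type $\sigma$ with the genus, legs and roots of $v$, such that $I_w\supset I_v$ for every vertex $w$. Let $C_\sigma\subset V_\sigma$ be the open cone where all lengths, and all $x_{w,i}$ with $i\in I_w\smallsetminus I_v$, are positive. Adding a large multiple of $\mathbf 1_{I_v}$ to every $x_w$ turns a point of $C_\sigma$ into a realization.

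\begin{lemma}\label{L:model}
There is a toroidal stack $\fB_v$, finite over $\fM_0$, whose strata correspond to the degenerations $\sigma$ of $v$. The open part of $V(\sigma)$ is $[U_\sigma/T_\sigma]/\Aut\sigma$, and it maps to $\fM_0$ by $\phi_\sigma$. Its cone has interior $C_\sigma/N_{I_v,\RR}$ and lattice $\Lambda_\sigma/N_{I_v}$.
\end{lemma}
\begin{proof}
We adapt the construction of \cite{AW,MW}. Put $I=I_v$, and fix a root $h_0$ and a projection $N\to N_I$. Give twisted curves the logarithmic structure of \cite{Ol}. A section of $\overline M_C^{\mathrm{gp}}$ is then described by values at the vertices and integral slopes. The smoothing parameter of a node corresponds to $\ell_e/r_e$, and the integral slope to $r_hu_h$. Write $f(h)$ for the value of $f$ at $v(h)$.

Let $\fB'$ classify logarithmic twisted curves with a section $f$ of $N\otimes\overline M_C^{\mathrm{gp}}$ such that the markings have the prescribed slopes, $f_i\ge0$ for $i\notin I$, and $f(h_0)$ projects to zero in $N_I$. Near a curve with edge set $E$, the stack of twisted curves is smooth over $[\bA^1/\Gm]^E$. The tropical solutions of our conditions form a cone complex over $\RR_{\ge0}^E$, and $\fB'$ is locally the pullback of the Artin fan of this complex. So $\fB'$ is algebraic and toroidal, with the stated cones and lattices.

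Put $\fB_v=\fB'\times BT_I$, and let $\cP$ be the universal $T_I$-torsor. Map $\fB_v$ to $\fM_0$ by $L_i=\cO(f_i)\otimes\cP_i$, with $s_i=0$ for $i\in I$ and $s_i$ canonical for $i\notin I$. The stratum of $\sigma$ in the product of the Artin fan with $BT_I$ is $BT_\sigma$. Its pullback, once the dual graph is identified with $\sigma$, is $[U_\sigma/T_\sigma]$. Trivializing $\cO(f_i)$ by monomials gives \eqref{E:standard} and the stated gluing. In particular $\fB_v\to\fM_0$ is representable and quasi-finite on each stratum.

Next we show that it is of finite type. Over an open substack of $\fM_0$ of finite type, the graphs, indices and degrees $\deg L_i|_{C_w}=\sum_{h\text{ at }w}u_{h,i}$ are bounded. Cut a realization at a general level of the $i$-th coordinate. The edges crossing that level upwards have positive $i$-th slopes, and their sum is
\begin{equation}\label{E:bound}
\sum_{w\text{ below}}\Big(\deg L_i|_{C_w}-\sum_{\text{roots $h$ at }w}u_{h,i}\Big).
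\end{equation}
So the slopes are bounded, and only finitely many strata occur.

For properness it suffices to check the valuative criterion for discrete valuation rings $R$ whose generic point maps to the interior of $\fB_v$. Trivialize $\cP$ at the generic point. We obtain rational sections of the $L_i$, with product $1$, which equal $s_i$ for $i\notin I$. Their divisors are supported on the markings and the special fiber. The curve over $R$ is logarithmically regular, so these divisors are sections $f_i$ of $\overline M_C^{\mathrm{gp}}$ \cite[Theorem 11.6]{Ka}. We can change the trivialization so that $f(h_0)$ projects to zero, and this determines it up to $T_I(R)$. We have thus extended $f$ and $\cP$. Any extension arises in this way from a trivialization of $\cP$ over $R$, so the extension is unique.
\end{proof}

By construction, the restriction of $L_i$ to the section at a root $h$ is
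\begin{equation}\label{E:fiber}
L_i|_h=\cO(f_i(h))\otimes\Theta_h^{r_hu_{h,i}}\otimes\cP_i .
\end{equation}

\subsection{Decomposition into rigid types}
The next statement is the orbifold form of the decomposition theorem of \cite{ACGS1}.

\begin{proposition}\label{P:decomp}
We have $[K]^\vir=\sum_\tau[\tau,1]/|\Aut\tau|$, where $\tau$ runs over the rigid types of genus $g$ with $n$ legs and no roots.
\end{proposition}
\begin{proof}
Let $\fB'$ now classify logarithmic twisted curves with sections $f_1,\dots,f_m\ge0$, of slope zero on the legs, whose sum comes from the base. Let $\fB\to\fB'$ be the torsor of trivializations of $\cO(\sum f_i)$. The bundles $\cO(f_i)$ define a morphism $\fB\to\fM$, which is an isomorphism over $t\ne0$. The proof of Lemma \ref{L:model}, with $f_i=\Div s_i$ in the valuative criterion, shows that $\fB$ is toroidal and finite over $\fM$. So $[Z_0]$ is the pushforward of the divisor of $t$ on $\fB$.

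This divisor is the height function. Its components correspond to rays of positive height, that is, to rigid types. If the primitive vector of the ray of $\tau$ has height $d$, then the component has multiplicity $d$, and its open part is $[U_\tau/\mu_d]/\Aut\tau$. Since $U_\tau\to[U_\tau/\mu_d]$ has degree $d$, the component contributes $\deg(\phi_\tau)[Z_\tau]/|\Aut\tau|$. Now apply $\rho^!$.
\end{proof}

\section{Splitting a type}\label{S:split}

\subsection{The displacement lemma}
Let $\fX$ be a toroidal stack of finite type with affine stabilizers. Suppose we are given piecewise linear functions of two kinds:
\begin{itemize}
\item $f_a,f_a'\ge0$ for $a\in A$, with isomorphisms $\cO(f_a)\simeq\cO(f_a')=:L_a$;
\item $w_b$ for $b\in B$, with $\cO(w_b)$ trivial.
\end{itemize}
Subdivide $\fX$ along $f_a=f_a'$ and $w_b=0$. On the subdivision, intersect the effective Cartier divisors $\min(f_a,f_a')$ and the classes $c_1(\cO(\max(0,w_b)))$. Pushing forward gives a class $\alpha\in A_*(\fX_A)$, where $\fX_A$ is the intersection of the supports of all the $f_a$ and $f_a'$.

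Choose real numbers $q_a,q_a'>0$ and $q_b$, linearly independent over $\QQ$. Put $y_a=f_a-q_a$ and $y_a'=f_a'-q_a'$. Let $\kappa$ give each $a$ one of four states: matched, with the equation $y_a=y_a'$; pinned, with the equation $y_a=0$; pinned, with the equation $y_a'=0$; or Chern, with no equation. Add the equations $w_b=q_b$. Call a pair $(\kappa,\sigma)$ \emph{good} if the number of equations is $\dim\sigma$ and they have a solution in the interior of $\sigma$ with all $y_a,y_a'\ge0$. Let $d(\kappa,\sigma)$ be the absolute value of the determinant of their linear parts on the lattice of $\sigma$.

\begin{lemma}\label{L:displace}
In $A_*(\fX_A)$ we have
\[
\alpha=\sum_{(\kappa,\sigma)\text{ good}}(-1)^{\#\text{matched}}\,d(\kappa,\sigma)\prod_{a\text{ Chern}}c_1(L_a)\cap[V(\sigma)].
\]
\end{lemma}
\begin{proof}
At a point $x$ of a cone $\sigma$, list those of the equations $y_a=0$, $y_a'=0$, $y_a=y_a'$, $w_b=q_b$ that hold, omitting the third when the first two hold. Their constant terms are independent over $\QQ$, and their linear parts are rational. Therefore
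\begin{equation}\label{E:generic}
\text{their linear parts are independent on the span of $\sigma$.}
\end{equation}
This only requires $q$ to avoid finitely many rational hyperplanes. Away from these hyperplanes the set of good pairs is locally constant, because \eqref{E:generic} prevents a solution from reaching a face or satisfying a further equation. After perturbing and scaling, we may assume that $q$ is integral and that \eqref{E:generic} still holds.

On $\fX\times\bA^1$, let $t$ be the piecewise linear function of the zero fiber. Put $Y_a=f_a-q_at$, $Y_a'=f_a'-q_a't$ and $Y_b=w_b-q_bt$. Subdivide along the zero loci of $Y_a$, $Y_a'$, $Y_a-Y_a'$ and $Y_b$, and set
\[
D_a=\max(0,\min(Y_a,Y_a')),\qquad H_b=c_1(\cO(\max(0,Y_b))).
\]
Since $q_a,q_a'>0$, the intersection of the divisors $D_a$ lies over $\fX_A\times\bA^1$. So $\prod D_a\prod H_b$ pushes forward to a class on $\fX_A\times\bA^1$. Its restriction over $1$ is $\alpha$, and hence so is its restriction over $0$.

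The zero fiber of the subdivision is $\sum\mu_xV(x)$, where $x$ runs over the vertices of the induced polyhedral decomposition of the cones. Fix $x$, lying in the interior of $\sigma$. If some $y_a$ or $y_a'$ is negative at $x$, then $D_a$ misses $V(x)$. If $w_b(x)\ne q_b$ for some $b$, then $H_b$ is trivial on $V(x)$. Suppose neither happens. Then $V(x)$ lies over $\fX_A$. Up to exchanging $y_a$ and $y_a'$, the divisor $D_a$ has the following form near $V(x)$:
\[
\begin{array}{c|c}
\text{at }x&D_a\\\hline
0<y_a<y_a'&Y_a\\
0<y_a=y_a'&Y_a-\max(0,Y_a-Y_a')\\
0=y_a<y_a'&\max(0,Y_a)\\
0=y_a=y_a'&\max(0,\min(Y_a,Y_a'))
\end{array}
\]
The class of $Y_a$ is $c_1(L_a)$, which is pulled back from $\fX$.

Expand the product, and let $j$ be the number of factors in a given term that are not of the form $c_1(L_a)$. By \eqref{E:generic} we have $j\le\dim\sigma$. The inequality is strict if the last row occurs, or if $Y_a$ is chosen in the second row. The morphism $V(x)\to V(\sigma)$ has relative dimension $\dim\sigma$, so the terms with $j<\dim\sigma$ push forward to zero. The remaining terms correspond to the good pairs, and have the stated signs and Chern classes.

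For a good pair, $x$ is the only solution in $\sigma$, so it is fixed by monodromy. The generic fiber of $V(x)\to V(\sigma)$ is then a complete toric variety with lattice $(\Lambda\oplus\ZZ)/\ZZ(\mu_xx,\mu_x)$, where $\Lambda$ is the lattice of $\sigma$. Each of the $j$ factors has the form $\max(0,g_k-q_kt)$, and is the pullback of a point of $\mathbb P^1$ under the character $g_k-q_kt$. The degree of their product is the absolute determinant of these characters. Multiplying by $\mu_x$ gives the absolute determinant of $(t,g_1-q_1t,\dots,g_j-q_jt)$ on $\Lambda\oplus\ZZ$, which is $d(\kappa,\sigma)$.
\end{proof}

\subsection{Splittings}
Let $\Psi:V\to\RR^k$ be a surjection, with a volume given on $V$ and a volume $\omega$ on the kernel. Define $|\det(\Psi,\omega)|$ by
\[
\omega\wedge\Psi^*\mathrm{vol}_{\RR^k}=|\det(\Psi,\omega)|\,\mathrm{vol}_V .
\]

Let $\tau$ be a realizable type with at least one edge, all of whose edges have nonzero slope. Regard its vertices $v$ as types, with the halves of edges as additional roots. For these halves choose vectors $q_h\in\RR_{>0}^m$ whose coordinates are linearly independent over $\QQ$.

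Let $\kappa$ be a choice of states on the edges of $\tau$ in which every $i\in I_e\smallsetminus S_e$ is matched. Let $\sigma=(\sigma_v)$ be a tuple of degenerations of the vertices. For $x\in\prod C_{\sigma_v}$ put $y_h=x_{v(h)}-q_h$, where $v(h)$ is now a vertex of some $\sigma_v$. Consider the equations \eqref{E:system} for these $y_h$, with unknowns $x$ and $\ell\in\RR^{E(\tau)}$, together with the inequalities
\begin{equation}\label{E:ineq}
y_{h,i},\ y_{h',i}\ge0\qquad\text{whenever $i\notin I_e$ is not free.}
\end{equation}
No sign is imposed on $\ell$. Let $\Psi$ be the linear part of the equations, defined on $\bigoplus V_{\sigma_v}\oplus\RR^{E(\tau)}$. Its kernel contains $V_\tau$.

\begin{definition}
The pair $(\kappa,\sigma)$ is a \emph{splitting} of $\tau$ for $q$ if this system has a solution and $\ker\Psi=V_\tau$.
\end{definition}

The independence of the coordinates of $q$ has two consequences. First, $\Psi$ is surjective whenever the equations have a solution. Second, in a splitting the inequalities \eqref{E:ineq} are strict, apart from the pinned ones. Indeed, a further equality would give a further independent linear form vanishing on $V_\tau$. Note also that in a splitting no edge of $\sigma_v$ has slope zero, since its length would enlarge $\ker\Psi$.

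\begin{proposition}\label{P:split}
For any volumes $\omega_v$ on the spaces $V_{\sigma_v}$, we have in $A_*(K_\tau)$
\[
[\tau,\omega]=\sum_{\text{splittings}}\frac{\sgn(\kappa)\,|\det(\Psi,\omega)|}{\prod_v|\Aut\sigma_v|}\;
\gl_*\Big(\prod_ec_e\cap\Delta^!\prod_v[\sigma_v,\omega_v]\Big).
\]
Here the source of $\Psi$ has the volume $\prod\omega_v\prod d\ell_e$, and $\sgn(\kappa)$, $c_e$ and $J_e$ are defined as in \ref{S:guide}.
\end{proposition}
\begin{proof}
\textsc{Step 1: equations for the glued locus.}
Let $\fX\to\prod\fB_v$ be the $T^{E(\tau)}$-torsor of isomorphisms between the $T$-torsors at the two halves of each edge. Let $A$ be the set of pairs $a=(e,i)$ with $i\notin I_e$. For such a pair put $f_a=f_i(h)$ and $f_a'=f_i(h')$. By \eqref{E:fiber}, the bundles $\cO(f_a)$ and $\cO(f_a')$ on $\fX$ are both identified with $L_i|_h$. Let $s_a,s_a'$ be their canonical sections, and define $\fF\subset\fX$ by the equations $s_a=s_a'$. For $i\in I_e$ the section $s_i$ vanishes at both $h$ and $h'$. So there is a gluing morphism $\fF\to\fM_0$, which is proper, quasi-finite and of Deligne--Mumford type.

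Identify $N_{I_e}$ with $\ZZ^{I_e\smallsetminus\{\min S_e\}}$ by omitting a coordinate. Choose a basis $(w_b)_{b\in B}$ of the integral linear forms that vanish on the image of $\partial_\tau$. Each component $w_{b,e}$ is a combination of coordinates, and hence a character of $T$. We also write $w_b$ for the piecewise linear function $\sum_ew_{b,e}(f(h')-f(h))$. Apply these characters to \eqref{E:fiber}. The tangent lines cancel because $w_{b,e}(u_h)=0$, and the torsors $\cP$ cancel because $w_b$ kills the image of each $N_{I_v}$. Hence $\cO(w_b)$ is trivialized on $\fX$, and its canonical rational section becomes a rational function $z_b$.

Let $\fY^\circ$ be the locus in the interior of $\fX$ where $s_a/s_a'=1$ and $z_b=1$ for all $a$ and $b$. Let $\fY\subset\fF$ be its closure. Let $U'\to U_\tau$ parametrize sections of the nodal gerbes; this morphism has degree $\prod r_e^{-1}$. The gluing isomorphisms defined by $U'$ satisfy the equations of $\fY^\circ$. The characters in these equations cut out the image of $\prod T_{I_v}\times\Gm^{E(\tau)}$ in $T^{E(\tau)}$. Thus $\fY^\circ=[U'/H_\tau]$, and
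\begin{equation}\label{E:degree}
\deg(\phi_\tau)[Z_\tau]=n_\tau\Big(\prod_er_e\Big)\gl_*[\fY].
\end{equation}

\textsc{Step 2: the class of $\fY$.}
Subdivide $\fX$ along $f_a=f_a'$ and $w_b=0$. The functions $s_a/s_a'$ and $z_b$ then define a morphism to $(\mathbb P^1)^{A\sqcup B}$. It is equivariant for $T^{E(\tau)}$, which acts on the target through part of a basis of its characters. So it is a trivial fibration over the open torus. Its fiber over $1$ is therefore reduced, has the expected codimension, and is the closure of $\fY^\circ$.

The divisor $s_a/s_a'=1$ equals $\Div(s_a-s_a')-\min(f_a,f_a')$. The divisor $z_b=1$ has line bundle $\cO(\max(0,w_b))$. Hence $[\fY]\in A_*(\fF)$ is the pushforward of
\[
\sum_{A'\subset A}(-1)^{|A'|}\prod_{a\notin A'}\Div(s_a-s_a')\prod_{a\in A'}\min(f_a,f_a')\prod_bc_1(\cO(\max(0,w_b))).
\]
Declare the $a\notin A'$ to be free. Apply Lemma \ref{L:displace} to $A'$ and $B$, with
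\[
q_a=q_{h,i},\qquad q_a'=q_{h',i},\qquad q_b=\sum_ew_{b,e}(q_{h'}-q_h).
\]
The equations $w_b=q_b$ say exactly that the equations \eqref{E:system} with $i\in I_e$ can be solved by translating each $\sigma_v$ in $N_{I_v,\RR}$ and choosing $\ell$. That solution is unique up to $V_\tau$. So the good pairs are the splittings. The signs combine to $\sgn(\kappa)$. The torsor $\fX$ and the remaining divisors $\Div(s_a-s_a')$ make up $\Delta_\cA^!$. We obtain
\begin{equation}\label{E:Y}
[\fY]=\sum_{\text{splittings}}\sgn(\kappa)\,d(\kappa,\sigma)\prod_ec_e\cap\Delta_\cA^!\prod_v[V(\sigma_v)].
\end{equation}

\textsc{Step 3: multiplicities.}
Apply $\rho^!$ to \eqref{E:degree} and \eqref{E:Y}, and use Lemmas \ref{L:glue} and \ref{L:model} and Costello's formula. The assertion does not depend on the $\omega_v$, so let $\Lambda_{\sigma_v}$ have covolume $1$. Each edge creates two roots, and hence a factor $r_e^2$ in $\prod[\sigma_v,\omega_v]$. We get the asserted formula with
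\[
\covol_\omega(\Lambda_\tau)\,n_\tau\,d(\kappa,\sigma)\Big/\prod_er_e
\]
in place of $|\det(\Psi,\omega)|$.

It remains to see that these numbers agree. Compute the determinant of $\Psi$ on the lattice $\bigoplus\Lambda_{\sigma_v}\oplus\bigoplus r_e\ZZ$. On the sublattice $\bigoplus N_{I_v}\oplus\bigoplus r_e\ZZ$, the rows with $i\notin I_e$ vanish and the other rows form $\partial_\tau$. This block contributes $\covol_\omega(\Lambda_\tau)\,n_\tau$. The induced map on the quotient is given by the $w_b$ and the rows with $i\notin I_e$, and contributes $d(\kappa,\sigma)$. Finally, passing from the lattice $r_e\ZZ$ to the volume $d\ell_e$ divides the determinant by $r_e$.
\end{proof}

\section{Degeneration formula}\label{S:formula}

\subsection{Statement for cycles}

\begin{theorem}\label{T:cycle}
In the Chow group of the stack of $n$-pointed twisted stable maps to $W_0$ of genus $g$ and class $\beta$,
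\[
[K]^\vir=\sum_{G\in\Omega}\frac{\sgn(G)\,|\det\Phi_G|}{(|P|)_{2|E(G)|}}\;\gl_*\Big(\prod_ec_e\cap\Delta^!\prod_v[v]\Big).
\]
Only finitely many terms are nonzero.
\end{theorem}

We will apply Proposition \ref{P:split} repeatedly. First we show that the outcome is recorded by the system \eqref{E:system}.

\subsection{Resolutions}
We now allow diagrams to have roots, and solutions to have any constant real height $\sum_ix_{v,i}>0$ in place of $1$. Let $z=(x,\ell)$ be an admissible solution for a diagram $G$. Then $z(0)$ satisfies \eqref{E:tropical} in every coordinate. This follows from condition (c) for an unmatched $i\notin S_e$, from \eqref{E:system} for all other $i\ne\min S_e$, and from the common height for $i=\min S_e$.

Contract the edges with $\ell_e(0)=0$, and replace each $I_v$ by the support of $x_v(0)$. We call the result $(\tau,\xi)$ the \emph{limit} of $z$; the remaining edges keep their labels. Here $\tau$ is a type realized by $\xi$, provided its roots satisfy the sign condition, as they will below. Every pinned coordinate vanishes on $\xi$, so
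\begin{equation}\label{E:kernel}
V_\tau\subset\ker\Phi_G .
\end{equation}

\begin{definition}
Let $\xi$ be a realization of a labelled type $\tau$. A \emph{resolution} of $(\tau,\xi)$ is a diagram $G$ which has an admissible solution with limit $(\tau,\xi)$, and for which $\Phi_G$ is surjective with kernel $V_\tau$.
\end{definition}

A rigid type has a unique realization of height $1$, and it is rational. By \eqref{E:kernel}, the set $\Omega$ is the disjoint union of the sets of resolutions of the labelled rigid types.

Suppose $I\subset I_v$ for all vertices $v$ of $\tau$. By condition (c), each $i\in I\smallsetminus S_e$ is matched on every edge $e$ of a resolution. Therefore translating by a vector of $\RR^I$ preserves solutions. It also preserves admissibility and the set of resolutions, as long as $\xi$ stays positive.

In the next lemma we assume that the lengths of $\xi$ lie in the field generated by the coordinates of some labels, and we consider only diagrams that avoid those labels. The vectors
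\[
q_h=\ell_e(\xi)\,p_h
\]
then have coordinates independent over $\QQ$. For a splitting $(\kappa,\sigma)$ of $\tau$ for $q$, let $\xi_v$ be the realization of $\sigma_v$ obtained from a solution by adding a large multiple of $\mathbf 1_{I_v}$. It is unique up to translation in $\RR^{I_v}$. Its lengths are rational linear combinations of the coordinates of $q$, so our assumption is inherited by $(\sigma_v,\xi_v)$ once its edges receive new labels.

\begin{lemma}\label{L:recursion}
\begin{enumerate}
\item If $\tau$ has no edges, then its only resolution is $\tau$.
\item Otherwise, a resolution $G$ is equivalent to the following data, with all labels distinct: a splitting $(\kappa,\sigma)$ of $\tau$ for $q$, labellings of the $\sigma_v$, and resolutions $G_v$ of the $(\sigma_v,\xi_v)$. Moreover
\begin{equation}\label{E:mult}
|\det(\Phi_G,\omega)|=|\det(\Psi,\omega)|\prod_v|\det(\Phi_{G_v},\omega_v)| .
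\end{equation}
\item For a resolution, every solution that reduces to $\xi$ at $\eps=0$ is admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $\tau$ has no edges, and let $z$ be an admissible solution of a resolution $G$, with limit $\xi$. Since $\Phi_G$ is surjective, the solutions of height zero form a free $\RR[[\eps]]$-module whose reduction is $V_\tau$. The elements of $V_\tau$ are translations. They have all lengths zero, so they solve \eqref{E:system} exactly, and they generate this module. The constant $z(0)$ is a solution for the same reason. So $z-z(0)$ is a translation, and all lengths of $z$ vanish. Hence $G$ has no edges and equals $\tau$. This proves (1), and (3) in this case.

We prove the rest by induction on the number of edges of $G$.

\textsc{From a resolution to a splitting.}
Let $z=z(0)+\eps z'$ be admissible with limit $(\tau,\xi)$. Let $G_v$ be the part of $G$ contracted to $v$, and put
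\[
z^v=z'|_{G_v}+M\mathbf 1_{I_v},\qquad M\gg0 .
\]
On the edges of $G_v$, every $i\in I_v\smallsetminus S_e$ is matched, so translations in $\RR^{I_v}$ solve the equations of $G_v$. Hence $z^v$ is a solution. It is admissible: the lengths and the coordinates outside $I_v$ have just been divided by $\eps$, and the coordinates in $I_v$ have positive constant term. Let $(\sigma_v,\xi_v)$ be its limit. Then $\sigma_v$ is a degeneration of $v$.

Let $\kappa$ consist of the states on the edges of $\tau$. By (c), each $i\in I_e\smallsetminus S_e$ is matched. For a half $h$ of such an edge,
\begin{equation}\label{E:first}
y_h=x_{v(h)}(0)+\eps\,\big(x'_{v(h)}(0)-q_h\big)+O(\eps^2).
\end{equation}
Taking coefficients of $\eps$ shows that $z'(0)$ solves the system attached to $(\kappa,\sigma)$, including \eqref{E:ineq}. Thus $\Psi$ is surjective on $\bigoplus V_{\sigma_v}\oplus\RR^{E(\tau)}$, and its kernel contains $V_\tau$.

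On the other hand, $\Phi_G$ is block triangular. So each $\Phi_{G_v}$ is surjective, and the rows belonging to the edges of $\tau$ are surjective on $\bigoplus\ker\Phi_{G_v}\oplus\RR^{E(\tau)}$, with kernel exactly $V_\tau$. By \eqref{E:kernel} we have $V_{\sigma_v}\subset\ker\Phi_{G_v}$. Comparing dimensions gives $V_{\sigma_v}=\ker\Phi_{G_v}$ and $\ker\Psi=V_\tau$. So $(\kappa,\sigma)$ is a splitting, and $G_v$ is a resolution of $(\sigma_v,\xi_v)$. These data depend only on $G$, because $z'(0)$ is determined up to $V_\tau$. The block triangular form gives \eqref{E:mult}.

\textsc{From a splitting to a resolution.}
Given the data in (2), join the $G_v$ along the edges of $\tau$, with the states $\kappa$, to form $G$. By the block triangular form, $\Phi_G$ is surjective with kernel $V_\tau$. The point $\xi$, extended by constants on the $G_v$, solves \eqref{E:system} at $\eps=0$. By surjectivity it lifts to a solution.

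Let $z$ be any lift, and define $z'$ and $z^v$ as above. Then $z'(0)|_{G_v}$ lies in $\ker\Phi_{G_v}=V_{\sigma_v}$. By \eqref{E:first}, the vector $z'(0)$ solves the equations of the splitting, so it agrees with the given solution up to $V_\tau$. Hence $z^v(0)$ is a translate of $\xi_v$, and $z^v$ is admissible by part (3) for $G_v$. Undoing the translation and the scaling shows that $z$ satisfies (a)--(c) on each $G_v$.

On an edge $e$ of $\tau$, the length is a positive unit. Condition (c) holds because an unmatched $i\notin S_e$ lies outside $I_e$. Condition (b) holds for $i\in I_e\smallsetminus S_e$ because $y_{h,i}(0)>0$. For $i\notin I_e$ it follows from \eqref{E:first} and the strictness of \eqref{E:ineq}, the pinned coordinates being exactly zero. So $z$ is admissible. The two constructions are mutually inverse, which proves (2). Since $z$ was an arbitrary lift, (3) follows as well.
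\end{proof}

\subsection{End of proof}
\begin{proof}[Proof of Theorem \ref{T:cycle}]
Call a type without roots \emph{relevant} if the dual graph of some map of class $\beta$ in $K$ contracts onto it, compatibly with genera, legs and indices, in such a way that $L_i$ has degree $\sum_{h\text{ at }v}u_{h,i}$ on the subcurve at $v$. A relevant type has at most $\nu$ edges, and its contractions are relevant. Any term below whose underlying type is not relevant is zero, because its support is empty.

Start from Proposition \ref{P:decomp}. Discard the irrelevant types, and average over all labellings of the others. Whenever a term has a factor $[\tau,\omega]$ with an edge, that factor comes with labels and a realization $\xi$. Replace it using Proposition \ref{P:split} with $q_h=\ell_e(\xi)p_h$. Then discard the irrelevant terms, and average over all labellings of the new edges by unused labels. The substitution is legitimate because Proposition \ref{P:split} holds in $A_*(K_\tau)$, where the Gysin maps of the earlier edges are defined, and these maps commute with proper pushforward, with Chern classes and with each other.

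By \eqref{E:bound}, each step produces finitely many relevant terms. Each step assigns states to at least one more edge, so no term undergoes more than $\nu$ steps. At the end, every factor has no edges. By Lemma \ref{L:recursion}, the final terms correspond bijectively to the relevant diagrams in $\Omega$.

The automorphism group of a type acts freely on its labellings. So at each step, summing with weight $1/|\Aut|$ and averaging over labellings is the same as summing over labelled isomorphism classes and dividing by the number of labellings. For a diagram $G$ these numbers multiply to $(|P|)_{2|E(G)|}$. The signs multiply to $\sgn(G)$. By \eqref{E:mult}, with lattice volumes on the final vertices, the determinants multiply to $|\det\Phi_G|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Gluing changes nothing near the legs. So $\psi_j$ and the evaluation at the $j$-th leg pull back under $\gl$ to the corresponding objects on the factors. Cap Theorem \ref{T:cycle} with the insertions and take degrees. By the projection formula, $\Delta^!$ may be replaced by the class $\prod_e\sum_{\delta_e\in F_e}\delta_e\times\tilde\delta_e^\vee$. The integral over $\prod[v]$ then factors over the vertices, with the Koszul sign.
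\end{proof}

\appendix
\section{Reduction to normal crossings}\label{A:reduction}
\subsection{Roots along the components}
For stacks, semistable reduction follows directly from resolution of singularities. We recall the argument.

\begin{proposition}\label{P:reduction}
Let $W\to B$ be a flat proper family of Deligne--Mumford stacks over a smooth curve, with projective coarse space, and smooth away from $b_0$. Near $b_0$, after a finite base change, the family of smooth fibers extends to a family as in Proposition \ref{P:definv}.
\end{proposition}
\begin{proof}
Resolution and principalization are functorial for smooth morphisms \cite{Ko}, so they apply to stacks. We may therefore assume that $W$ is smooth and that the special fiber is $\sum a_iX_i$ with simple normal crossings. Let $r$ be a common multiple of the $a_i$, and take the root of order $r/a_i$ along each $X_i$. The resulting stack is smooth, and its special fiber is $r$ times a reduced simple normal crossings divisor. So it maps to $B(\sqrt[r]{b_0})$. Pull back along the \'etale cover of $B(\sqrt[r]{b_0})$ given by an $r$-th root of a local coordinate. The total space stays smooth, and the special fiber becomes reduced. The new coarse space is finite over the old one, hence projective.
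\end{proof}

\section{Comparison with expansions}\label{A:compare}
\subsection{Smooth pairs}
This appendix serves only to identify the case $m=2$ with \cite{AF}. The argument is the one used for varieties in \cite{ACW,AMW}. Put $X=X_{\{1\}}$, $D=X_{\{1,2\}}$ and $\cD=\cA_{\{1\}}=[\bA^1/\Gm]$. Let $v$ be a vertex with $I_v=\{1\}$ whose roots have nonzero slopes, and omit the sections at the roots. Let $\cK$ be the stack of $\mathfrak r$-twisted stable maps to expansions of $(X,D)$ defined in \cite{AF}, with indices $r_h$ and contact orders $r_hu_{h,2}$.

\begin{proposition}\label{P:compare}
The stabilization morphism $\cK\to K$ carries $[\cK]^\vir$ to $\rho^![Z_v]$.
\end{proposition}
\begin{proof}
The twisted expansions of $X$ are the pullbacks $X'=X\times_\cD\cD'$ of the twisted expansions $\cD'$ of $\cD$ \cite{ACFW}. Let $\fN$ be the stack of transversal maps $C\to\cD'$ from twisted prestable curves. Such a map is smooth, except at those nodes of $C$ that do not lie over the singular locus. Its deformations are therefore unobstructed, and those nodes can be smoothed. So $\fN$ is smooth over the stack of expansions, and smooth curves in unexpanded targets are dense in it. The triangle of cotangent complexes for $C\to X'\to\cD'$ shows that $[\cK]^\vir$ is the virtual pullback of $[\fN]$ for the obstruction theory given by $R\pi_*\Theta$.

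Let $\fN'$ classify objects of $\fN$ together with a contraction $p:C\to\bar C$ of marked twisted curves, satisfying $Rp_*\cO_C=\cO_{\bar C}$, and a factorization of $C\to\cD$ through $\bar C$. By the condition on $p$, an infinitesimal deformation of $C$ induces a unique deformation of $\bar C$ and $p$, and a deformation of the line bundle and section descends uniquely. So $\fN'\to\fN$ is \'etale.

Restrict to the open substack where $\bar C\to\cD$ has the discrete data of $v$, and where $C\to\bar C\times_\cD\cD'$ is representable, is $\mathfrak r$-twisted, and has finitely many automorphisms over $\bar C\to\cD$. A map $C\to X'$ is the same as its stabilization $\bar C\to X$ together with a compatible map $C\to\cD'$. Hence $\cK=K_{\fN'}$. The obstruction theories agree by the projection formula for $p$.

Suppose $\bar C$ is smooth and satisfies \eqref{E:standard}. A tree contracted by $p$ carries at most one marking. By stability and transversality, it is a chain of covers of fibers lying over a root, each with exactly two special points. An expansion of positive length would then have infinitely many automorphisms. So the target is unexpanded, and the lift exists and is unique by \cite[Lemma 1.3.1]{AF}. Thus $\fN'\to Z_v$ is an isomorphism over a dense open substack. Since $\cK$ is proper \cite{AF}, Costello's formula applies.
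\end{proof}

For $m=2$, the right hand side of Theorem \ref{T:main} therefore coincides with that of \cite[Theorem 0.4.1]{AF}. It follows that the invariants of $W_0$ coincide too.

\end{document}
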